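# Breaking the 1/d barrier for exact nearest neighbors and halfspace emptiness

Claude

*Autonomous unpublished manuscript*

**Abstract.** Since the early 1990s, the best bounds for exact proximity problems in fixed dimension $d$ have saved only a factor $n^{\Theta(1/d)}$ over brute force. For every sufficiently large $d$ we save $n^{\Omega(1/d^{0.9})}$. With $O(n^{1+\varepsilon})$ space and preprocessing time, exact nearest-neighbor and halfspace-emptiness queries take $O(n^{1-\sqrt\varepsilon/d^{0.9}})$ time. Bichromatic closest pair, diameter and Euclidean minimum spanning tree take $O(n^{2-1/d^{0.9}})$ time. The algorithms are deterministic and accept arbitrary real inputs. The main tool is a correlation theorem for low-rank matrices that are almost entirely positive.

## 1. Introduction

Partition trees answer simplex queries in $O(n^{1-1/d})$ time with linear space [1, 2]. Wang [3] recently saved a power of $\log n$ in this bound for counting and emptiness. The larger question is whether the *exponents* given by partition trees are inherent. We show that they are not for halfspace emptiness and the proximity problems that reduce to it.

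### Previous results

To our knowledge, these are the best previous bounds for large fixed $d$. We ignore factors $n^\delta$ with $\delta>0$ arbitrarily small.

* **Queries.** With space $S\ge n$, halfspace-emptiness and extreme-point queries take time $n/S^{1/\lfloor d/2\rfloor}$. Exact nearest-neighbor queries take time $n/S^{1/\lceil d/2\rceil}$. These bounds are due to Clarkson [4], Matoušek [5], and Agarwal and Matoušek [6]; see also [2].
* **Offline problems.** Improving on Yao [7], Agarwal, Edelsbrunner, Schwarzkopf and Welzl [8] obtained time $n^{2-2/(\lceil d/2\rceil+1)}$ for bichromatic closest pair and Euclidean minimum spanning tree. Diameter and maximum inner product also stand at $n^{2-\Theta(1/d)}$. See [9] for a 2026 account.
* **Incidences.** Chan and Har-Peled [10] proved that a $K_{k,k}$-free containment graph of $n$ points and $n$ halfspaces has $O(n^{2-2/(\lfloor d/2\rfloor+1)})$ edges.

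Erickson's lower bounds for halfspace emptiness in the partition-graph model [11] leave room for savings as large as $n^{\Theta(1/\sqrt d)}$.

### New results

We work in the real RAM. An *extreme-point query* asks for a data point minimizing a given linear function. There is an absolute constant $d_0$ such that the following hold for every fixed $d\ge d_0$.

**Theorem 1.** Fix $\varepsilon\in[1/d,1]$. Any $n$ points in $\mathbb R^d$ can be preprocessed deterministically in $O(n^{1+\varepsilon})$ time and space so that extreme-point, halfspace-emptiness, and exact Euclidean nearest- and farthest-neighbor queries take worst-case time
$$O\big(n^{1-\sqrt\varepsilon/d^{0.9}}\big).$$

For example, space $n^{1+1/d^{0.1}}$ gives query time $n^{1-1/d^{0.95}}$. The previous tradeoff needs space $n^{\Omega(d^{0.05})}$ for this query time.

**Theorem 2.** Bichromatic closest pair, diameter, maximum inner product, Hausdorff distance and Euclidean minimum spanning tree for $n$ points in $\mathbb R^d$ can be computed deterministically in time $O(n^{2-1/d^{0.9}})$.

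**Theorem 3.** A $K_{k,k}$-free containment graph of $n$ points and $n$ halfspaces in $\mathbb R^d$ has $O_{d,k}(n^{2-1/d^{0.9}})$ edges.

The constant $d_0$ and the hidden constants are very large. We claim no improvement in small dimensions, with strictly linear space, or for simplex counting.

In Theorem 3, the number $0.9$ cannot be replaced by anything below $1/2$. There are $K_{k,k}$-free point–hyperplane configurations in $\mathbb R^r$ with $n^{2-O(1/r)}$ incidences [12], and squaring the hyperplane equations gives halfspaces in dimension $O(r^2)$.

### Method

We replace partitions by overlapping covers. The obstruction to a good cover is a distribution on incident point–halfspace pairs whose two coordinates are very weakly correlated. Sections 2 and 3 show that no such distribution exists when incidences are rare. Sections 4 and 5 derive the covers and the data structure.

Hypercontractivity is a familiar obstruction in approximate near-neighbor search [13]. Our use of positivity is related to discrepancy arguments for nonnegative low-rank matrices [14]. We also use Forster's normalization [15], Maurey's sampling argument [16], and $\varepsilon$-nets [17].

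## 2. The correlation theorem

In Sections 2 and 3, $D$ is sufficiently large and all implied constants are absolute. Logarithms are natural. Put
$$K=D^{0.11},\qquad \gamma=\frac{K}{2D}=\tfrac12D^{-0.89}.$$
Call $(\alpha,\beta)$ *admissible* if $0<\alpha\le\beta\le D^{-1/3}$ and $\alpha\beta\le\gamma^2$. Write $p=1/(1-\alpha)$ and $q=1/(1-\beta)$.

**Theorem 4.** Let $X,Y$ be finite families of vectors in $\mathbb R^D$. Let $\pi$ be a probability measure on the pairs $(x,y)$ with $\langle x,y\rangle<0$, with marginals $\mu,\nu$. Suppose that, for some admissible $(\alpha,\beta)$,
$$\mathbb E_\pi f(x)g(y)\le\|f\|_{L^p(\mu)}\|g\|_{L^q(\nu)}\quad\text{for all }f,g\ge0.\tag{1}$$
Then $(\mu\times\nu)\{\langle x,y\rangle\le0\}\ge D^{-20}$.

We assume for contradiction that
$$(\mu\times\nu)\{\langle x,y\rangle\le0\}<D^{-20}.\tag{2}$$

The plan is to reveal $x$ in rounds and follow the conditional distribution of $y$. Positivity makes the component of $x$ orthogonal to a given small subspace cheap to describe (Lemma 7). Linear independence then forces each round to deplete the distribution of $y$ in a few directions (Lemma 8). After enough rounds, the second moments of $y$ have changed by more than (1) permits.

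### Normalization

Discard vectors of mass zero. Split every vector into many equally likely copies, choosing the copies of $x$ and $y$ independently. This preserves (1), since averaging over copies does not increase norms.

Perturb the copies without changing the sign of any nonzero inner product. We may thus assume that all atoms of $\mu$ and $\nu$ have mass at most $e^{-D}$, and that any $D$ vectors on either side are linearly independent.

Following Forster, minimize $\mathbb E_\nu\log|My|$ over matrices with $\det M=1$. To see that a minimum exists, note that general position and compactness give $c>0$ such that, for every $M$, all but at most $D-1$ vectors satisfy $|My|\ge c\|M\|$. The exceptions satisfy $|My|\ge|y|\,\|M\|^{1-D}$ and have negligible mass. So the objective tends to infinity with $\|M\|$.

At the minimum, differentiating along $e^{sS}M$ for traceless symmetric $S$ shows that $My/|My|$ has second-moment matrix $I/D$. Replace $y$ by $\sqrt D\,My/|My|$ and $x$ by $M^{-\top}x$. Signs are unchanged, and now
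$$|y|^2=D,\qquad \int yy^\top d\nu=I.$$

### Consequences of weak correlation

For nonempty $A\subseteq X$, let $\nu_A$ be the law of $y$ under $\pi$ given $x\in A$. Put
$$\phi_A=\frac{d\nu_A}{d\nu},\qquad \Sigma_A=\int yy^\top d\nu_A,\qquad \Delta_A=\int(1-\phi_A)_+\,yy^\top d\nu .$$
Given a partition of $X$, we write $\mathbb E_A$ for the average over its cells with weights $\mu(A)$.

We first use the standard fact that hypercontractivity bounds correlation [18]. Insert $f=1+sf_0$ and $g=1+sg_0$ in (1), where $f_0,g_0$ have mean zero. Comparing the terms of order $s^2$ and optimizing the scale of $f_0$ gives
$$\mathbb E_\pi f_0g_0\le\sqrt{(p-1)(q-1)}\,\|f_0\|_2\|g_0\|_2\le \frac KD\|f_0\|_2\|g_0\|_2 .$$
Hence $\|\mathbb E[g_0\mid x]\|_2\le (K/D)\|g_0\|_2$. Apply this to the centered entries of $y$ and of $yy^\top$:
$$\mathbb E\,\big|\mathbb E[y\mid x]-\mathbb Ey\big|^2\le K^2/D,\qquad \mathbb E_A\|\Sigma_A-I\|_F^2\le K^2.\tag{3}$$
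The second bound holds for the partition into singletons, and therefore for every partition by Jensen's inequality.

Set
$$t=K^6\log^4D,\qquad \kappa=\frac1{K^2\log D},\qquad m=\lceil(400K)^2\rceil,\qquad T=4m.$$
Call a partition *small* if it has at most $e^t$ cells. Since $\alpha\le\gamma$ and $K^9=D^{0.99}$, we have $\alpha t=o(\kappa)$.

**Lemma 5.** Every small partition has the following properties.

(a) If $0\le F(A,y)\le C$ and $A(x)$ is the cell of $x$, then
$$\mathbb E_\pi F(A(x),y)\le2\,\mathbb E_A\!\int F(A,y)\,d\nu+2CD^{-20}.$$

(b) There are symmetric matrices $G_A$ with $\Delta_A\preceq\kappa I+G_A$ and $\mathbb E_A\|G_A\|_F\le2K$.

*Proof.* Let $B_A=\{y:\phi_A(y)>1+\kappa\}$ and $s_A=\nu_A(B_A)$. Then $\nu(B_A)\le s_A/(1+\kappa)$. Applying (1) to the indicators of $A$ and $B_A$ gives
$$s_A^\beta\le\mu(A)^{-\alpha}(1+\kappa)^{-(1-\beta)}.$$
If $\mu(A)\ge e^{-t}D^{-20}$, the right side is at most $e^{-\kappa/2}$, so $s_A\le e^{-\kappa/(2\beta)}\le D^{-20}$. The other cells have total mass at most $D^{-20}$. Thus $\mathbb E_As_A\le2D^{-20}$, which proves (a).

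For (b), use $(1-\phi_A)_+\le1-\phi_A+\kappa+\phi_A\mathbf 1_{B_A}$ and take
$$G_A=I-\Sigma_A+\int_{B_A}yy^\top d\nu_A .$$
By (3), $\mathbb E_A\|G_A\|_F\le K+2D^{-19}$. ∎

We also need a crude cutting lemma with explicit dependence on the dimension.

**Lemma 6.** Let $Z$ be a finite set in a real vector space of dimension at most $T$, and let $\ell$ be a random affine function. Then $Z$ can be split into $D^{O(T)}$ parts so that, for each part, $\ell$ takes both a positive and a negative value on it with probability at most $D^{-20}$.

*Proof.* The ranges $\{\ell:\ell(a)<0<\ell(b)\}$ have VC-dimension $O(T)$. They therefore have a $D^{-22}$-net of size $D^{O(1)}$ [17].

Cut a simplex containing $Z$ along the zero hyperplanes of the net, and take the barycentric subdivision. The arrangement has $D^{O(T)}$ cells, each with $D^{O(T)}$ flags of faces, so we obtain $D^{O(T)}$ simplices. Assign each point of $Z$ to a simplex containing it.

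No function of the net takes both signs on one of these simplices. A function that does must take both signs on its vertices. A union bound over at most $D^2$ ordered pairs of vertices finishes the proof. ∎

## 3. Proof of Theorem 4

### 3.1 A cheap refinement

**Lemma 7.** Let $\mathcal P$ be a partition of $X$ with at most $e^{t/2}$ cells. For each cell $A$, let $U_A$ be a linear subspace of dimension at most $T$. There is a refinement $\mathcal P'$, splitting each cell into $D^{O(K^2)}$ parts, with the following property.

Draw $x\sim\mu$, and let $A$ and $A'$ be its cells in $\mathcal P$ and $\mathcal P'$. With probability at least $0.99$, we have $x\notin U_A$, and $v_x=x/\operatorname{dist}(x,U_A)$ satisfies
$$\int\min\{\langle v_x,y\rangle^2,D\}\,d\nu_{A'}(y)\le\frac1{64}.\tag{4}$$

*Proof.* By general position, the event $x\in U_A$ has probability at most $e^tTe^{-D}=o(1)$. On this event set $v_x=x$. In all cases write $v_x=u_x+z_x$ with $u_x\in U_A$ and $z_x\perp U_A$. Then $|z_x|\le1$.

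Let $h_x(y)$ be $\langle u_x,y\rangle$ clipped to the interval $[-2\sqrt D,2\sqrt D]$, and put
$$\psi_x(y)=h_x(y)+\langle z_x,y\rangle.$$
Since $|\langle z_x,y\rangle|\le\sqrt D$, the number $\psi_x(y)$ has the same sign as $\langle x,y\rangle$. Moreover,
$$\min\{\langle v_x,y\rangle^2,D\}\le\psi_x(y)^2\le9D.\tag{5}$$

**Step 1: fix $h_x$.** In each cell $A$, apply Lemma 6 to the points $u_x$ and the function $u\mapsto\langle u,y\rangle-\tau$. Here $y\sim\nu$, and $\tau$ is independent and uniform in $[-2\sqrt D,2\sqrt D]$. This gives a small partition $\mathcal B$ whose cells $B$ satisfy
$$\int o_B\,d\nu\le4\sqrt D\,D^{-20},\qquad\text{where }o_B(y)=\max_{x\in B}h_x(y)-\min_{x\in B}h_x(y).$$

For any small partition $\mathcal C$ refining $\mathcal B$, consider the following experiment. Draw $(x,y)\sim\pi$. Then draw a fresh $x'$ from $\mu$ conditioned on the $\mathcal C$-cell of $x$. Let $B$ be their common cell in $\mathcal B$, and put
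$$\xi=o_B(y)+2\max\{-\psi_{x'}(y),0\}\le10\sqrt D .$$
Lemma 5(a), (2) and (5) give $\mathbb E\xi\le D^{-19}$, and hence $\mathbb E\xi^2\le D^{-18}$. Since $\psi_x(y)<0$ always,
$$|\psi_{x'}(y)|\le\psi_{x'}(y)-\psi_x(y)+2\max\{-\psi_{x'}(y),0\}\le\langle z_{x'}-z_x,y\rangle+\xi.\tag{6}$$

**Step 2: an $L^1$ bound.** Run the experiment with $\mathcal C=\mathcal B$. Let $w_x=z_x-\bar z_B$, where $\bar z_B$ is the mean of $z$ on the cell of $x$. Then $\mathbb Ew_x=0$, $\mathbb E|w_x|^2\le1$ and $|w_x|\le2$. By (3),
$$\mathbb E\langle z_{x'}-z_x,y\rangle=-\mathbb E\big\langle w_x,\ \mathbb E[y\mid x]-\mathbb Ey\big\rangle\le K/\sqrt D .$$
So (6) gives $\mathbb E|\psi_{x'}(y)|\le K/\sqrt D+D^{-19}$.

For a second fresh sample $x''$ from the same cell,
$$|\langle z_{x'}-z_{x''},y\rangle|\le|\psi_{x'}(y)|+|\psi_{x''}(y)|+o_B(y).$$
Averaging over $x''$ and using Jensen's inequality yields
$$\mathbb E|\langle w_{x'},y\rangle|\le3K/\sqrt D.\tag{7}$$

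**Step 3: compress $z_x$.** By Carathéodory's theorem, each $\nu_B$ can be replaced by a probability measure $\tilde\nu_B$ on at most $D^2+2$ vectors of $Y$ that preserves the means of both $yy^\top$ and $\mathbb E_{x\in B}|\langle w_x,y\rangle|$. Call $x\in B$ *regular* if
$$\int|\langle w_x,y\rangle|\,d\tilde\nu_B\le3000K/\sqrt D\qquad\text{and}\qquad\|\Sigma_B-I\|_F\le1000K.$$
By (3), (7) and Markov's inequality, $x$ is regular with probability at least $0.998$.

*Claim.* For $1/D\le\delta\le1$, the regular points of $B$ can be split into $D^{O(K^2/\delta^2)}$ parts, in each of which the vectors $z_x$ form a set of diameter at most $\delta$.

To prove this, write $w_x=\Sigma_Bw_x+(I-\Sigma_B)w_x$.

The first term equals $\int\langle w_x,y\rangle y\,d\tilde\nu_B$. It lies in the convex hull of $O(D^2)$ fixed vectors $\pm3000Ky/\sqrt D$, each of norm $3000K$. Sample $j$ vectors independently from this convex combination. Their average has mean squared error at most $(3000K)^2/j$. Taking $j=O(K^2/\delta^2)$ shows that the first term is within $\delta/8$ of one of $D^{O(K^2/\delta^2)}$ fixed vectors.

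The second term is within $\delta/8$ of its projection onto the eigenspaces of $I-\Sigma_B$ whose eigenvalues have absolute value at least $\delta/16$. These have total dimension $O(K^2/\delta^2)$, and the projection has norm at most $2000K$. A $\delta/8$-net of that ball has size $D^{O(K^2/\delta^2)}$.

Thus $w_x$ is within $3\delta/8$ of one of $D^{O(K^2/\delta^2)}$ fixed vectors, proving the claim.

**Step 4: the refinement.** Fix $\delta=10^{-3}$. Obtain $\mathcal P'$ by splitting each $B$ into its irregular points and the parts given by the claim. Each cell of $\mathcal P$ has now been split into $D^{O(K^2)}$ parts.

For the analysis only, refine $\mathcal P'$ further to $\mathcal P''$ by using the claim with accuracy $\delta/\sqrt K$. This partition has at most $e^{t/2}D^{O(K^3)}$ cells, so it is small. Choose a representative in each of its cells, and let $\zeta_x$ be the $z$-vector of the representative of $x$.

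Run the experiment with $\mathcal C=\mathcal P'$. Let $\mathbf 1_{\rm reg}$ indicate that $x$, or equivalently $x'$, is regular. By (3),
$$\mathbb E\,\mathbf 1_{\rm reg}\langle\zeta_x-z_x,y\rangle^2\le\frac{\delta^2}K\,\mathbb E\|\Sigma_{\{x\}}\|\le\frac{\delta^2}K(1+K)\le2\delta^2.$$
For regular points we also have $\int\langle z_{x'}-\zeta_x,y\rangle^2d\nu=|z_{x'}-\zeta_x|^2\le\delta^2$. So Lemma 5(a), applied to $\mathcal P''$, gives
$$\mathbb E\,\mathbf 1_{\rm reg}\langle z_{x'}-\zeta_x,y\rangle^2\le2\delta^2+o(1).$$
Squaring (6) now shows that $\mathbb E\,\mathbf 1_{\rm reg}\psi_{x'}(y)^2\le13\delta^2$.

Here $x'\sim\mu$, and given $x'$ the law of $y$ is $\nu_{A'}$. By (5) and Markov's inequality, the regular points violating (4) have mass at most $64\cdot13\delta^2<0.001$. The total failure probability is below $0.01$. ∎

### 3.2 Every partition can be refined with a gain

For $A'\subseteq A$, define
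$$J_{A,A'}(y)=\mathbf 1\big[\phi_A(y)\ge\tfrac12,\ \phi_{A'}(y)\le\tfrac14\big],\qquad \Gamma(A,A')=\max_\Pi\int J_{A,A'}(y)\,|\Pi y|^2d\nu .$$
The maximum is over orthogonal projections of rank at most $T$. The *gain* of a refinement is the mean of $\Gamma(A,A')$, where $A$ and $A'$ are the old and new cells of $x\sim\mu$.

**Lemma 8.** Every partition $\mathcal P$ with at most $e^{t/2}$ cells has a refinement of gain at least $1/10$ that splits each cell into $D^{O(K^2)}$ parts.

*Proof.* In every cell $A$, draw independent samples $x_1^A,\dots,x_T^A$ from $\mu$ conditioned on $A$. For each $i$, apply Lemma 7, by a fixed rule, to the subspaces
$$U_A^i=\operatorname{span}\{x_j^A:j\ne i\}.$$
Call the resulting refinement $\mathcal P^i$.

Now choose a cell $A$ with probability $\mu(A)$. Let $A^i$ be the $\mathcal P^i$-cell of $x_i^A$. For each $i$, the point $x_i^A$ has law $\mu$ and is independent of the data defining $\mathcal P^i$.

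Call $i$ *good* if $x_i^A$ satisfies the conclusion of Lemma 7. By Markov's inequality, at least $T/2=2m$ indices are good with probability at least $0.98$. By Lemma 5(b), $\|G_A\|_F\le20K$ with probability at least $0.9$. Suppose both events occur, and keep exactly $2m$ good indices.

Each vector $v_i=x_i^A/\operatorname{dist}(x_i^A,U_A^i)$ is at distance at least $1$ from the span of the others. So the $v_i$ are linearly independent, and their dual basis, taken within their span, consists of vectors of norm at most $1$.

Let $W$ be the matrix whose columns are this dual basis. Since $\|W\|_F^2\le2m$, the $m$ smallest of its $2m$ singular values are at most $\sqrt2$. Let $\Pi$ project onto the corresponding left singular vectors.

The projection of $y$ onto the span of the $v_i$ is $W(\langle v_i,y\rangle)_i$. Hence $|\Pi y|^2\le2\sum_i\langle v_i,y\rangle^2$. As also $|\Pi y|^2\le D$,
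$$|\Pi y|^2\le2\sum_i\min\{\langle v_i,y\rangle^2,D\}.$$
By (4),
$$\int|\Pi y|^2\min_i\phi_{A^i}\,d\nu\le m/16.$$
We also have $\operatorname{tr}(\Pi\Delta_A)\le\kappa m+20K\sqrt m\le m/8$.

For every $y$,
$$1\le2(1-\phi_A)_++4\min_i\phi_{A^i}+\sum_iJ_{A,A^i}.$$
Indeed, either $\phi_A<\frac12$, or every $\phi_{A^i}>\frac14$, or some $J_{A,A^i}=1$. Multiply by $|\Pi y|^2$ and integrate:
$$m\le\frac m4+\frac m4+\sum_i\Gamma(A,A^i).$$

Thus $\sum_{i=1}^T\Gamma(A,A^i)\ge T/8$ with probability at least $0.88$. For a uniformly random $i$, the expected gain of $\mathcal P^i$ is therefore at least $0.11$. Some outcome has at least this gain. ∎

### 3.3 The total gain is too large

Let $L=\lceil K^4\log^{5/2}D\rceil$. Starting from the trivial partition, apply Lemma 8 $L$ times. This is allowed because the number of cells never exceeds $D^{O(K^2L)}\le e^{t/2}$.

Draw $x\sim\mu$, and let $A_0\supseteq\dots\supseteq A_L$ be its cells. Write $\phi_j=\phi_{A_j}$ and $J_j=J_{A_{j-1},A_j}$. Let $\Pi_j$ attain $\Gamma(A_{j-1},A_j)$.

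For each fixed $y$, the sequence $\phi_j(y)$ is a nonnegative martingale. After a step with $J_j(y)=1$, another such step requires it to climb from at most $\frac14$ to at least $\frac12$. By the maximal inequality, this has conditional probability at most $\frac12$. So with $N(y)=\sum_jJ_j(y)$ and $R=\lceil2\log_2D\rceil$, we have $\Pr[N(y)>R]\le D^{-2}$.

Define
$$Q_j=\int J_j\,(1-\phi_L)_+\,\mathbf 1[N\le R]\;yy^\top d\nu .$$
When $J_j(y)=1$, the conditional mean of $1-\phi_L(y)$ after round $j$ is at least $\frac34$. Therefore
$$\mathbb E\operatorname{tr}(\Pi_jQ_j)\ge\frac34\cdot\frac1{10}-D\cdot D^{-2}\ge\frac1{20}.\tag{8}$$

For an upper bound, write $\Delta=\Delta_{A_L}$ and $G=G_{A_L}$. By construction,
$$0\preceq Q_j\preceq\Delta,\qquad\sum_jQ_j\preceq R\Delta.$$
Let $H$ project onto the eigenspaces of $\Delta$ with eigenvalue at least $2\kappa$, and let $H'=I-H$. Lemma 5(b) gives
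$$0\preceq\tfrac12H\Delta H\preceq H\Delta H-\kappa H\preceq HGH,$$
so $\|H\Delta H\|_F\le2\|G\|_F$.

Since $Q_j$ is positive semidefinite, $Q_j\preceq2HQ_jH+2H'Q_jH'$. Also $H'Q_jH'\preceq2\kappa I$. Hence
$$\operatorname{tr}(\Pi_jQ_j)\le2\sqrt T\,\|HQ_jH\|_F+4\kappa T.$$
Positive semidefinite matrices have nonnegative Frobenius inner products, so
$$\sum_j\|HQ_jH\|_F\le\sqrt L\,\Big\|\sum_jHQ_jH\Big\|_F\le2R\sqrt L\,\|G\|_F.$$
Sum over $j$, take expectations, and compare with (8):
$$\frac1{20}\le8RK\sqrt{T/L}+4\kappa T=O(\log^{-1/4}D).$$
This is false for large $D$, which proves Theorem 4. ∎

## 4. Incidences and covers

Let $X$ be a finite family of points and $Y$ a finite family of halfspaces in $\mathbb R^d$. Let $E\subseteq X\times Y$ be the set of incidences, and put $D=d+1$. After shifting boundaries slightly, homogeneous coordinates represent incidences by negative inner products and all other pairs by positive ones. In this section, $\mu$ and $\nu$ are the *uniform* probability measures on $X$ and $Y$.

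**Lemma 9.** Let $(\alpha,\beta)$ be admissible, and let $\sigma$ be a probability measure on $E$. Let $f,g\ge0$ maximize $\Lambda=\int f(x)g(y)\,d\sigma$ subject to $\|f\|_{L^p(\mu)}=\|g\|_{L^q(\nu)}=1$. Then $\Lambda\ge1$, the measure $\pi=fg\sigma/\Lambda$ has marginals $f^p\mu$ and $g^q\nu$, and
$$(f^p\mu\times g^q\nu)(E)\ge D^{-20}.$$

*Proof.* Constant functions give $\Lambda\ge1$. Multiply a single value $f(x)$ by $1+s$, renormalize, and differentiate at $s=0$. This gives $\pi(\{x\}\times Y)=f(x)^p\mu(x)$. The other marginal is analogous.

Comparing $(f,g)$ with $(ff',gg')$ for arbitrary $f',g'\ge0$ now gives exactly (1) for $\pi$ and its marginals. Apply Theorem 4. ∎

**Proof of Theorem 3.** Take $\sigma$ uniform on $E$ and $\alpha=\beta=\gamma$. Independently draw $k$ points from $f^p\mu$ and $k$ halfspaces from $g^q\nu$. By Lemma 9 and two applications of Jensen's inequality, all $k^2$ pairs are incident with probability at least $D^{-20k^2}$.

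In a $K_{k,k}$-free graph, this event requires a repeated vertex. So some vertex has marginal mass at least $c=D^{-20k^2}/k^2$. By symmetry, suppose it is a point $x$. Since $f(x)\le n^{1-\gamma}$ and $\sum_yg(y)\le n$,
$$c\le c\Lambda\le\frac{f(x)\sum_yg(y)}{|E|}\le\frac{n^{2-\gamma}}{|E|}.$$
Finally, $\gamma\ge d^{-0.9}$ for large $d$. ∎

The next lemma supplies the branching rule of the data structure.

**Lemma 10.** Let $(\alpha,\beta)$ be admissible, and put $a=\alpha/2$. Suppose each halfspace of $Y$ contains at most an $\eta$-fraction of $X$. Put
$$\lambda=1+\log(|X||Y|),\qquad\theta=2D^{20}\eta^a\lambda^4.$$
There are nonempty sets $A_i\subseteq X$, rational numbers $s_i\in[1/|Y|,1]$, and index sets $I(y)$ for $y\in Y$, such that
$$\sum_i\mu(A_i)^{1-a}s_i^{1-\beta}\le\theta,$$
and, for every $y\in Y$,
$$X\cap y\subseteq\bigcup_{i\in I(y)}A_i,\qquad\sum_{i\in I(y)}\mu(A_i)^{1-a}s_i^{-\beta}\le\theta.$$

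*Proof.* Give each nonempty rectangle $A\times B\subseteq X\times Y$ the *cost* $\mu(A)^{1-a}\nu(B)^{1-\beta}$. For a probability measure $\sigma$ on $E$, let $M$ be the largest ratio of $\sigma(A\times B)$ to cost. We first bound $M$ from below.

Take $f,g$ from Lemma 9. Some halfspace $y_0$ has $f^p\mu$-measure at least $D^{-20}$. Let $f_0=f\mathbf 1_{y_0}$. Then $\int f_0g\,d\sigma\ge D^{-20}$, while Hölder's inequality gives $\|f_0\|_{1/(1-a)}\le\eta^a$.

For $r\ge1$ and a nonnegative function $h$ on a uniform space of $N$ points,
$$\int_0^\infty\Pr[h>s]^{1/r}ds\le\int_0^{N\|h\|_r}\min\{1,\|h\|_r/s\}\,ds=(1+\log N)\|h\|_r.$$
Writing $f_0$ and $g$ as integrals of the indicators of their level sets, we obtain
$$D^{-20}\le\int f_0g\,d\sigma\le M\eta^a\lambda^2.$$

Now cover $E$ greedily, each time taking $\sigma$ uniform on the uncovered incidences and choosing a rectangle attaining $M$. A chosen rectangle that covers a fraction $\rho$ of them costs at most $\rho D^{20}\eta^a\lambda^2$. These fractions sum to at most $1+\log|E|\le\lambda$. We obtain a cover by rectangles $A_i\times B_i$ of total cost at most $\theta/(2\lambda)$.

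Put $s_i=\nu(B_i)$ and $I(y)=\{i:y\in B_i\}$. The average over $y$ of $\sum_{i\in I(y)}\mu(A_i)^{1-a}s_i^{-\beta}$ equals the total cost. So the required bound holds for at least half of the halfspaces.

Fix $I(y)$ for those halfspaces and repeat on the rest, with a new uniform measure $\nu$. At most $2\lambda$ rounds are needed, so the total cost over all rounds is at most $\theta$. ∎

## 5. The data structure

We use Matoušek's simplicial partition theorem [1] in the following form. For fixed $d$ and $r$, any sufficiently large set of $n$ points in $\mathbb R^d$ can be partitioned deterministically, in $O(n)$ time, into $O(r)$ nonempty classes of size at most $n/r$. Each class lies in a simplex, and every hyperplane crosses $O(r^{1-1/d})$ of these simplices. The constants in the two counts depend only on $d$.

**Proof of Theorem 1.** We first treat extreme-point queries. Put $D=d+1$ and
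$$\alpha=\gamma\sqrt\varepsilon,\qquad\beta=\gamma/\sqrt\varepsilon,\qquad a=\alpha/2.$$
The pair $(\alpha,\beta)$ is admissible because $1/d\le\varepsilon\le1$. Let $r$ be a large constant, chosen below.

*Construction.* Each node $v$ has a set of $n_v$ data points and a *budget* $b_v$. The root has all $n$ points and budget $b=n^\varepsilon$. A node is a leaf, and stores its points in a list, if $b_v\le1$ or if $n_v$ is below a suitable constant.

At any other node, compute a simplicial partition and store one representative point from each class. Intersect the closure of each simplex with a box containing the data, obtaining a polytope with $O(1)$ vertices. Let $X$ be the family of all these vertices, labeled by class. Then $r\le|X|\le Cr$, where $C\ge1$ depends only on $d$.

For a linear function $\ell$, let $\tau$ be its minimum over the representatives, and put
$$y(\ell)=\{x\in X:\ell(x)<\tau\}.$$
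Take $\tau'$ slightly below $\tau$. Every polytope with a vertex in $y(\ell)$ has points strictly on both sides of the hyperplane $\{\ell=\tau'\}$, because it also contains its representative. Thus $y(\ell)$ contains at most a fraction $\eta=O(r^{-1/d})$ of $X$.

Let $Y$ consist of one halfspace for each subset of $X$ that can be cut off by a halfspace and has size at most $\eta|X|$. Then $|Y|=O(r^d)$, and $Y$ can be listed in constant time. Apply Lemma 10. Only finitely many incidence patterns occur, so its outputs can be tabulated in advance.

For each $i$, create a child with budget $s_ib_v$. Its point set is the union of the classes that have a vertex in $A_i$, so its size is at most
$$|A_i|\,n_v/r\le C\mu(A_i)n_v.$$
Since $\theta=O(r^{-a/d}\log^4r)$, we can choose $r$ so that $C\theta\le\frac12$.

*Queries.* At a leaf, scan the list. At any other node, compute $y(\ell)$ and recurse into the children indexed by $I(y(\ell))$. Return the best of their answers and the representatives.

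If a data point beats all representatives, then its polytope has a vertex in $y(\ell)$. Its class therefore belongs to a visited child. By induction, the answer is exact.

*Analysis.* Define
$$\mathsf S(v)=n_v^{1-a}b_v^{1-\beta},\qquad\mathsf Q(v)=n_v^{1-a}b_v^{-\beta}.$$
By Lemma 10, the sum of $\mathsf S$ over all children of $v$ is at most $\mathsf S(v)/2$. The sum of $\mathsf Q$ over the children visited by any query is at most $\mathsf Q(v)/2$.

Every node is nonempty, and all budgets are bounded below by a positive constant. Hence the tree is finite and $n_v=O(n^a\mathsf S(v))$. A node takes $O(n_v)$ time and space to build, so the total is
$$O\big(n^a\,\mathsf S(\text{root})\big)=O(nb)=O(n^{1+\varepsilon}).$$

A visited leaf with $b_v\le1$ costs $O(n_v)=O(n^a\mathsf Q(v))$. Every other visited node costs $O(1)=O(b^\beta\mathsf Q(v))$, since $b_v\le b$. The query time is therefore
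$$O\big((n^a+b^\beta)\,n^{1-a}b^{-\beta}\big)=O\big(n^{1-\varepsilon\beta}+n^{1-a}\big)=O\big(n^{1-\gamma\sqrt\varepsilon/2}\big).\tag{9}$$

Halfspace emptiness takes one extreme-point query. For nearest or farthest neighbors, lift each data point $u$ to $(u,|u|^2)\in\mathbb R^{d+1}$. For a query point $w$, minimize or maximize the linear function $|u|^2-2\langle u,w\rangle$ of the lifted point. This uses $D=d+2$. In both cases $\gamma/2\ge d^{-0.9}$ for large $d$. ∎

**Proof of Theorem 2.** Split the data into $O(\sqrt n)$ groups of size at most $\lceil\sqrt n\rceil$, and build the structure with $\varepsilon=1$ on each. This takes $O(n^{3/2})$ time. By (9), answering $n$ queries against all groups takes $O(n^{2-\gamma/4})$ time.

This solves bichromatic closest pair, diameter, maximum inner product and Hausdorff distance. Euclidean minimum spanning tree reduces deterministically to bichromatic closest pair with an $O(\log^dn)$ factor overhead [8]. For large $d$ we have $\gamma/4>d^{-0.9}$, which absorbs this factor. ∎
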